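\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\tb}{\widetilde\beta}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
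\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{K-semistability of general cyclic covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Fano variety that is a cyclic cover of degree $k$ of a klt variety $Y$, branched along a general member of $|kL|$ with $L$ globally generated. Then $-K_X$ is the pullback of an ample class $H$ on $Y$. We prove that $X$ is K-semistable if and only if the stability threshold $\delta(Y;H)$ is at least $1$. In particular, K-semistability passes from a Fano variety to its general Fano cyclic covers when $L$ is proportional to the anticanonical class.

We deduce this from a Bertini theorem for log Fano pairs: a general member of $|kL|$ with coefficient at most $1-\frac1k$ imposes no obstruction to K-semistability beyond its effect on the polarization. The bound $1-\frac1k$ is optimal, and the theorem needs no proportionality assumption.
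\end{abstract}

\maketitle

\section{Introduction}

A basic problem in K-stability is to decide whether the general member of a given family of Fano varieties is K-semistable, that is, whether the family appears in the K-moduli space. The answer is known for all families of smooth Fano threefolds \cite{ACC}. In higher dimensions it is known for few classes (see \cite[\S2.1]{XZ26}), and the case of complete intersections in projective space was settled only recently \cite{CDG}.

This paper solves the problem for cyclic covers, in terms of an invariant of the base. Let $Y$ be a klt projective variety, let $L$ be a globally generated line bundle, and let $X\to Y$ be the cyclic cover of degree $k$ branched along a general divisor $B\in|kL|$. By \cite{LZ22,Zhu21}, the K-semistability of $X$ is equivalent to that of the pair $(Y,(1-\frac1k)B)$. The divisor $B$ enters the valuative criterion for this pair in two ways:
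\begin{enumerate}[label=(\roman*)]
\item\label{it:pol} it changes the polarization from $-K_Y$ to $H=-K_Y-(k-1)L$;
\item\label{it:disc} it lowers the log discrepancy of every valuation centered in $B$.
\end{enumerate}
A general $B$ does not contain the center of any valuation fixed in advance, so one may hope that \ref{it:disc} is harmless. The difficulty is that a destabilizing valuation can move with $B$. This does happen for linear systems that are not divisible: Sz\'ekelyhidi \cite{Sze13} showed that it occurs for smooth anticanonical curves on the blow-up of $\PP^2$ at a point. We show that it never happens for the branch divisor of a cyclic cover.

\subsection{Main results}
For a klt pair $(Y,\Delta)$ and an ample $\QQ$-divisor $H$, let $\delta(Y,\Delta;H)$ be the stability threshold (Section~\ref{sec:kstab}). We drop $\Delta$ if it is zero, and we drop $H$ if $H=-(K_Y+\Delta)$.

\begin{maintheorem}\label{thm:covers}
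Let $Y$ be a klt projective variety, $L$ a nontrivial globally generated line bundle, and $k\ge2$ an integer such that $H=-K_Y-(k-1)L$ is ample. Let $X\to Y$ be the cyclic cover of degree $k$ branched along a general member of $|kL|$. Then
\[ \min\{1,\delta(X)\}=\min\{1,\delta(Y;H)\}. \]
In particular, $X$ is K-semistable if and only if $\delta(Y;H)\ge1$.
\end{maintheorem}

For smooth $X$, the left side is the greatest Ricci lower bound of $X$ \cite{BBJ}. When $L$ is proportional to $-K_Y$, the theorem takes the following form.

\begin{maincorollary}\label{cor:prop}
In Theorem~\ref{thm:covers}, assume that $Y$ is Fano and $L\sim_\QQ-\mu K_Y$.
\begin{enumerate}
\item $X$ is K-semistable if and only if $\delta(Y)\ge1-(k-1)\mu$. In particular, if $Y$ is K-semistable, then so is $X$.
\item If $Y$ is K-stable and $L=jM$ with $M$ globally generated and $j\ge2$, then $X$ is K-polystable.
\end{enumerate}
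\end{maincorollary}

\subsubsection{General boundaries}
Theorem~\ref{thm:covers} follows from a statement about pairs, which also applies to fiber products of cyclic covers.

\begin{maintheorem}\label{thm:pairs}
Let $(Y,\Delta)$ be a projective klt pair. For $1\le j\le p$, let $L_j$ be a globally generated line bundle, $k_j\ge2$ an integer, and $c_j\in[0,1-\frac1{k_j}]$ a rational number. Assume that
\[ H=-\Big(K_Y+\Delta+\sum_j c_jk_jL_j\Big) \]
is ample. Then for general $B_j\in|k_jL_j|$ we have
\[ \min\Big\{1,\ \delta\Big(Y,\Delta+\sum_j c_jB_j\Big)\Big\}=\min\{1,\ \delta(Y,\Delta;H)\}. \]
\end{maintheorem}

For no $k$ can the constant $1-\frac1k$ be increased (Remark~\ref{rem:sharp}). Behind Theorem~\ref{thm:pairs} is a statement about the optimal degeneration of the pair, the algebraic counterpart of the K\"ahler--Ricci flow (Section~\ref{sec:optimal}).

\begin{maintheorem}\label{thm:optimal}
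In the setting of Theorem~\ref{thm:pairs}, there is a single valuation $v$ on $Y$ that induces the optimal degeneration of $(Y,\Delta+\sum c_jB_j)$ for all very general $(B_1,\dots,B_p)$. For these divisors, $v(B_j)=0$ for every $j$.
\end{maintheorem}

\subsubsection{Homogeneous and toric bases}
When $Y$ has many automorphisms, the criterion is explicit for every $L$.

\begin{maincorollary}\label{cor:explicit}
Let $X\to Y$ be as in Theorem~\ref{thm:covers}.
\begin{enumerate}
\item If $Y$ is a rational homogeneous space, then $X$ is K-semistable.
\item Suppose that $Y$ is smooth and toric. Write the polytope of $H$ as $\{x:\langle x,n_i\rangle+b_i\ge0\}$, where the $n_i$ are the primitive ray generators of the fan, and let $\bar x$ be its barycenter. Then $X$ is K-semistable if and only if
\[ \langle\bar x,n_i\rangle+b_i\le1\qquad\text{for all }i. \]
If all these inequalities are strict, then some smooth member of the family of $X$ is K-polystable.
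\end{enumerate}
\end{maincorollary}

We obtain K-polystability only in the cases of Corollaries~\ref{cor:prop}(2) and~\ref{cor:explicit}(2). We do not know whether $\delta(Y;H)>1$ always makes the general cover K-polystable.

\subsection{The method}
Suppose that the valuation $v$ inducing the optimal degeneration of $(Y,cB)$ is centered in $B=(f=0)$. By uniqueness, the filtration of $v$ depends rationally on the coefficients of $f$. We differentiate it in the direction $t^k$, where $t$ is a section of $L$ that does not vanish at the center. The leading term of this derivative generates a $\Ga$-action on the central fiber.

The central fiber carries a valuation $w$ that minimizes the functional defining the optimal degeneration. We compare $w$ with the midpoint between $w$ and a $\Ga$-translate of $w$. The integral term of the functional is strictly smaller at the midpoint. The log discrepancy term could be larger, since the action need not preserve the boundary. Because the direction $t^k$ is a $k$-th power, this loss is compensated as long as $c\le1-\frac1k$, and we reach a contradiction.

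\subsection{Relation to previous results}
Arezzo--Ghigi--Pirola \cite{AGP} and Dervan \cite{Der16} proved stability of cyclic covers of K\"ahler--Einstein and K-semistable Fano manifolds, respectively, when the branch divisor is proportional to $-K_Y$ and of large degree. For small degree, the standard approach is to interpolate in the coefficient of $B$. This requires proportionality, and it requires the stability of $B$ itself. Campo--DeVleming--Duarte Guerreiro \cite{CDG} proved in this way, by induction, that general Fano complete intersections are K-polystable. Theorem~\ref{thm:pairs} for $Y=\PP^n$ recovers their K-semistability. Covers with K-unstable base or non-proportional branch divisor have been treated one family at a time. Examples are the special Gushel--Mukai manifolds \cite{LW} and the threefold families 2.18 and 3.4 \cite{CFKP}, where K-stability is known.

The closest result to Theorem~\ref{thm:pairs} is due to Liu--Xu--Zhuang \cite{LXZ}. They showed that if $\delta(Y)<1$, then $(Y,\frac{1-\delta(Y)}{m}B)$ is K-semistable for general $B\in|{-mK_Y}|$ and sufficiently divisible $m$. There $m$ depends on $Y$ and the coefficient is very small, so the result does not reach cyclic covers.

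Our proof relies on the theory of optimal degenerations of Han--Li \cite{HL} and Blum--Liu--Xu--Zhuang \cite{BLXZ}. Controlling the midpoint of two valuations by the summation formula for multiplier ideals is an idea of Xu--Zhuang \cite{XZ21}, developed further in \cite{BLXZ}. Differentiation in a parameter direction is familiar from the study of Seshadri constants at very general points \cite{EKL}.

\subsection*{Outline}
Section~\ref{sec:prelim} states the results that we quote. Section~\ref{sec:additive} proves the key estimate, Proposition~\ref{prop:key}, on log Fano pairs with an additive group action. In Section~\ref{sec:vary} we construct such an action by varying the boundary. Section~\ref{sec:proofs} contains the proofs of the main theorems and two examples. Appendix~\ref{app:cox} compares log discrepancies on a variety and on its Cox ring.

\section{Preliminaries}\label{sec:prelim}

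\subsection{Notation and definitions}
The ground field is $\CC$. A \emph{log Fano pair} $(Z,D)$ is a projective klt pair, with $D$ an effective $\QQ$-divisor, such that $H=-(K_Z+D)$ is ample. We fix a sufficiently divisible integer $r$ and put
\[ R=\bigoplus_{m\in r\mathbb N}R_m,\qquad R_m=H^0(Z,mH). \]
Valuations are real valued and trivial on $\CC$, and the trivial valuation is allowed. We write $A_{Z,D}(v)$ for the log discrepancy. The value of $v$ on a section of a line bundle is computed in a local trivialization at the center of $v$.

\subsection{K-stability}\label{sec:kstab}
Let $(Y,\Delta)$ be a projective klt pair and $H$ an ample $\QQ$-divisor. Set
\[ S_H(E)=\frac1{\vol(H)}\int_0^\infty\vol(H-xE)\,dx,\qquad \delta(Y,\Delta;H)=\inf_E\frac{A_{Y,\Delta}(E)}{S_H(E)}, \]
where $E$ runs over prime divisors over $Y$. The function $S_H$ extends to valuations of finite log discrepancy, and the infimum over the nontrivial ones is the same \cite{BJ20}. We have $S_{\lambda H}=\lambda S_H$. By the Fujita--Li criterion, a log Fano pair is K-semistable exactly when its threshold is at least $1$ (see \cite{BJ20}).

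\begin{theorem}[\cite{BLX}]\label{thm:constr}
In a $\QQ$-Gorenstein family of log Fano pairs over a normal base, the function $\min\{1,\delta\}$ is constructible.
\end{theorem}

\begin{theorem}[\cite{LZ22,Zhu21}]\label{thm:galois}
Let $\pi\colon(Z',D')\to(Z,D)$ be a finite Galois cover of log Fano pairs with $K_{Z'}+D'=\pi^*(K_Z+D)$. Then $\min\{1,\delta(Z',D')\}=\min\{1,\delta(Z,D)\}$, and one pair is K-polystable if and only if the other is.
\end{theorem}

The equality of thresholds holds because the threshold of a K-unstable pair can be computed with invariant divisors \cite{Zhu21}.

\subsection{Filtrations and optimal degenerations}\label{sec:optimal}
Let $(Z,D)$ be a log Fano pair. A \emph{filtration} of $R$ is a collection of functions $N\colon R_m\setminus\{0\}\to\RR$, invariant under scalars, such that
\[ N(s+s')\ge\min\{N(s),N(s')\},\qquad N(ss')\ge N(s)+N(s'), \]
and $|N|\le Cm$ on $R_m$ for some constant $C$. The space $R_m$ has a basis $(s_i)$ with $N(\sum a_is_i)=\min\{N(s_i):a_i\ne0\}$; we call it \emph{adapted}. By \cite{BC}, the limit
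\[ I(N)=\lim_{m\to\infty}\frac1{\dim R_m}\sum_i e^{-N(s_i)/m} \]
exists. Replacing the adapted basis by another basis can only increase the sum.

\begin{lemma}\label{lem:semicont}
Let $N,N_1,N_2,\dots$ be filtrations such that $\liminf_iN_i(s)\ge N(s)$ for every nonzero homogeneous $s$. Then $\limsup_iI(N_i)\le I(N)$.
\end{lemma}

\begin{proof}
For sufficiently divisible $d$, let $N^{(d)}$ be the smallest filtration of $\bigoplus_jR_{jd}$ that agrees with $N$ on $R_d$. These canonical approximants converge to $N$ in the metric $d_1$ \cite[\S3]{BoJ}, so $I(N^{(d)})\to I(N)$. Fix $d$ and $\theta>0$. For $i\gg0$ we have $N_i\ge N-\theta d$ on a basis of $R_d$ adapted to $N$, hence on all of $R_d$. By multiplicativity, $N_i\ge N^{(d)}-\theta jd$ on $R_{jd}$. Thus $I(N_i)\le e^\theta I(N^{(d)})$. Now let $\theta\to0$ and $d\to\infty$.
\end{proof}

A valuation $v$ of finite log discrepancy defines a filtration and a number
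\[ N_v(s)=v(s)-mA_{Z,D}(v)\quad(s\in R_m),\qquad \tb_{Z,D}(v)=\log I(N_v). \]
Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\tb_{Z,D}(v)\ge A_{Z,D}(v)-S_H(v).
\end{equation}
Also, $\tb_{Z,D}(x\ord_E)=x\big(A_{Z,D}(E)-S_H(E)\big)+O(x^2)$ as $x\to0^+$. Hence $(Z,D)$ is K-semistable if and only if $\tb_{Z,D}\ge0$.

Let $\gr_vR=\bigoplus_{m,\lambda}\{s\in R_m:v(s)\ge\lambda\}/\{s\in R_m:v(s)>\lambda\}$, and write $\ini(s)$ for the initial form of $s$. Suppose that this ring is finitely generated and that $Z_0=\Proj\gr_vR$ is normal. The grading by $\lambda$ defines an action of a torus $\TT$ on $Z_0$. It also defines a valuation $w$, which takes the lowest weight $\lambda$ occurring in a section. For an effective Weil divisor $\Gamma$ on $Z$, let $\Gamma_0$ be the divisorial part of the subscheme of $Z_0$ cut out by the initial ideal of $\Gamma$. We define $D_0$ by linearity from the prime components of $D$.

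\begin{theorem}[\cite{HL,BLXZ}]\label{thm:HT}
The function $\tb_{Z,D}$ has a unique minimizer $v$. It is quasi-monomial, the ring $\gr_vR$ is finitely generated, and $(Z_0,D_0)$ is a log Fano pair. Moreover, $w$ is the minimizer of $\tb_{Z_0,D_0}$.
\end{theorem}

The pair $(Z_0,D_0)$ is the \emph{optimal degeneration} of $(Z,D)$. The last assertion of the theorem is equivalent to the weighted K-semistability of $(Z_0,D_0)$ \cite{HL}.

For a rational function $\varphi=s/s'$ with $s,s'\in R_m$, put $\ini(\varphi)=\ini(s)/\ini(s')$. The operation $\Gamma\mapsto\Gamma_0$ is additive, and
\begin{equation}\label{eq:divin}
\divi(\ini\varphi)=(\divi\varphi)_0.
\end{equation}
To see this, replace $v$ by a nearby divisorial valuation with the same graded ring and the same initial forms for finitely many given sections \cite{LX18}. Then $Z_0$ is the central fiber of a test configuration, which is smooth along the smooth locus of $Z_0$, and $\Gamma_0$ is the restriction of the closure of $\Gamma\times\CC^*$.

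\subsection{Multiplier ideals}
Let $(C,\Theta)$ be an affine klt pair. A function $s$ lies in the multiplier ideal $\cJ(C,\Theta;\prod\fd_i^{\gamma_i})$ if and only if
\begin{equation}\label{eq:mult}
U(s)+A_{C,\Theta}(U)>\sum_i\gamma_iU(\fd_i)
\end{equation}
for all nontrivial quasi-monomial valuations $U$ centered on $C$. It suffices to test the prime divisors on one log resolution of $\Theta$ and the $\fd_i$.

\begin{theorem}[Summation formula, \cite{Tak06,JM08}]\label{thm:sum}
For nonzero ideals $\fd_0,\dots,\fd_\nu$ and $\gamma>0$,
\[ \cJ\big(C,\Theta;(\fd_0+\dots+\fd_\nu)^\gamma\big)=\sum_{\gamma_0+\dots+\gamma_\nu=\gamma}\cJ\big(C,\Theta;\fd_0^{\gamma_0}\cdots\fd_\nu^{\gamma_\nu}\big). \]
\end{theorem}

\subsection{Cox rings}\label{sec:cox}
Let $(Z,D)$ be a log Fano pair. The Cox ring $\cR=\bigoplus_{\Gamma\in\Cl(Z)}H^0(Z,\Gamma)$ is finitely generated \cite{BCHM}, and it contains $R$. We use the following facts from \cite[\S\S1.5, 1.6, 4.2]{ADHL}.

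The ring $\cR$ is a normal domain. Away from codimension two, $C=\Spec\cR$ is a torsor over the smooth locus of $Z$ under the quasi-torus with character group $\Cl(Z)$. We call the identity component of this group the \emph{Cox torus}. The pullback $\Gamma_C$ of any Weil divisor $\Gamma$ on $Z$ is principal; in particular, $K_C$ is principal. An action of a connected linear algebraic group on $Z$ lifts, after a finite cover of the group, to an action on $\cR$ that preserves each graded piece.

The next lemma is proved in Appendix~\ref{app:cox}.

\begin{lemma}\label{lem:cox}
The pair $(C,D_C)$ is klt. Let $U$ be a quasi-monomial valuation centered on $C$ and invariant under the Cox torus, and let $u$ be its restriction to $\CC(Z)$. Then
\[ N_u(s)=U(s)-mA_{C,D_C}(U)\qquad\text{for all nonzero }s\in R_m. \]
\end{lemma}

\section{Log Fano pairs with an additive group action}\label{sec:additive}

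In this section, we prove the estimate in which the bound $1-\frac1k$ appears. If a torus $\TT$ acts on $Z$, then a real cocharacter $\eta$ of $\TT$ defines a \emph{weight valuation}. Its value on a sum of eigenfunctions with distinct characters $\chi$ is the minimum of the numbers $\langle\chi,\eta\rangle$.

\begin{proposition}\label{prop:key}
Let $(Z,D)$ be a log Fano pair with $D=\Theta+cB$, where $\Theta\ge0$, the Weil divisor $B$ is effective, $k\ge2$, and $0\le c\le1-\frac1k$. Let $\Ga\rtimes\TT$ act on $Z$, let $\xi$ be the vector field generating $\Ga$, and let $w$ be a weight valuation for $\TT$. Assume that there are an effective Weil divisor $T$ and a $\TT$-eigenfunction $z\in\CC(Z)$ such that:
\begin{enumerate}
\item $\Theta$ and $T$ are invariant under $\Ga\rtimes\TT$;
\item $\divi(z)=B-kT$ and $\xi(z)=1$;
\item $\varepsilon:=w(z)>0$.
\end{enumerate}
Then $w$ does not minimize $\tb_{Z,D}$.
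\end{proposition}

The following notation is in force for the rest of Section~\ref{sec:additive}.

\begin{notation}
Lift the action to the Cox ring $\cR$, and let $C=\Spec\cR$. Then $\xi$ is a locally nilpotent derivation of $\cR$. Let $\eta$ be the cocharacter defining $w$. Call an element of $\cR$ \emph{homogeneous} if it has a single class $\Gamma\in\Cl(Z)$ and is a $\TT$-eigenvector. If its character is $\chi$, its \emph{weight} is
\[ \langle\chi,\eta\rangle+\kappa\,(\Gamma\cdot H^{\dim Z-1}), \]
where $\kappa$ is fixed so large that nonconstant homogeneous elements have positive weight. Let $W$ be the valuation on $\cR$ that takes the lowest weight. It restricts to $w$ on $\CC(Z)$. Since $\xi(z)=1$, the derivation $\xi$ lowers weights by $\varepsilon$. Define a second valuation by
\[ W'(s)=W(e^{-\xi}s). \]
As $\Theta$ is $\Ga$-invariant, we have $A:=A_{C,\Theta_C}(W)=A_{C,\Theta_C}(W')$.

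Let $t\in\cR$ be an equation of $T$, and put $f=zt^k$, which is an equation of $B$. Both are homogeneous. With $\tau=W(t)$, we have
\[ \xi t=0,\qquad \xi f=t^k,\qquad W(f)=k\tau+\varepsilon. \]
The elements of class zero are constants, so $1\notin\xi(\cR)$. Since $t^k\in\xi(\cR)$, we can fix an integer $l$ with
\begin{equation}\label{eq:l}
0\le l\le k-1,\qquad t^l\notin\xi(\cR),\qquad t^{l+1}\in\xi(\cR).
\end{equation}
\end{notation}

\subsection{Valuations above the midpoint}
We first adapt the argument of \cite[\S3]{XZ21}, applying it to the function $t^l$ in place of the function $1$.

\begin{lemma}\label{lem:U}
There are divisorial valuations $U_1,U_2,\dots$, centered on $C$ and invariant under the Cox torus, such that
\begin{gather}
A_{C,\Theta_C}(U_\nu)+l\,U_\nu(t)\le A+l\tau\qquad\text{for all }\nu,\label{eq:U1}\\
\liminf_{\nu\to\infty}U_\nu(s)\ge\tfrac12\big(W(s)+W'(s)\big)\qquad\text{for all }s\in\cR.\label{eq:U2}
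\end{gather}
\end{lemma}

\begin{proof}
The subspace $\xi(\cR)$ is spanned by homogeneous elements. By \eqref{eq:l}, there is a linear form $\psi\colon\cR\to\CC$ with $\psi(t^l)=1$ that vanishes on $\xi(\cR)$ and on all homogeneous elements of weight different from $l\tau$. Then $\psi\circ e^{-\xi}=\psi$, and therefore
\begin{equation}\label{eq:psi}
\psi(s)\ne0\quad\Longrightarrow\quad W(s)\le l\tau\ \text{ and }\ W'(s)\le l\tau.
\end{equation}

Let $\fa_i=\{W\ge i\}$ and $\fa'_i=\{W'\ge i\}$ be the valuation ideals. For $\nu\ge1$, put
\[ \fc_\nu=\sum_{i=0}^\nu\fa_i\cap\fa'_{\nu-i},\qquad \gamma=\frac{2(A+l\tau)}\nu. \]
Suppose that $s\in\cJ\big(C,\Theta_C;\prod_i(\fa_i\cap\fa'_{\nu-i})^{\gamma_i}\big)$ with $\sum\gamma_i=\gamma$. By \eqref{eq:mult},
\[ W(s)+A>\sum_i i\gamma_i\qquad\text{and}\qquad W'(s)+A>\sum_i(\nu-i)\gamma_i. \]
Adding these gives $W(s)+W'(s)>2l\tau$, so $\psi(s)=0$ by \eqref{eq:psi}. Theorem~\ref{thm:sum} now shows that $\psi$ vanishes on $\cJ(C,\Theta_C;\fc_\nu^\gamma)$. Hence $t^l$ does not lie in this ideal.

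The ideal $\fc_\nu$ is invariant under the Cox torus. On an equivariant log resolution, we thus find a prime divisor $E$ with
\[ A_{C,\Theta_C}(E)+l\ord_E(t)\le\gamma\ord_E(\fc_\nu). \]
The pair $(C,\Theta_C)$ is klt by Lemma~\ref{lem:cox}. So $\ord_E(\fc_\nu)>0$, and $E$ is invariant. Let $U_\nu$ be the multiple of $\ord_E$ with $U_\nu(\fc_\nu)=\nu/2$. Then \eqref{eq:U1} holds.

For \eqref{eq:U2}, we may assume that $s\ne0$ and $\sigma:=W(s)+W'(s)>0$. If $j\sigma\ge\nu+1$, then $s^j\in\fa_i\cap\fa'_{\nu-i}$ for $i=\min\{\nu,\lfloor jW(s)\rfloor\}$. Hence
\[ U_\nu(s)\ge\frac{\nu}{2\lceil(\nu+1)/\sigma\rceil}, \]
and the right side tends to $\sigma/2$.
\end{proof}

\subsection{The log discrepancy}
Next, we take into account the part $cB$ of the boundary, which is not assumed to be $\Ga$-invariant.

\begin{lemma}\label{lem:A}
We have $\limsup_\nu A_{C,D_C}(U_\nu)\le A_{C,D_C}(W)$.
\end{lemma}

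\begin{proof}
By \eqref{eq:l}, we can write $t^{l+1}=\xi g$ with $g$ homogeneous of weight $(l+1)\tau+\varepsilon$. Put $g'=g+t^{l+1}$. Since $e^{-\xi}g=g-t^{l+1}$ and $e^{-\xi}g'=g$, we have
\[ W(g)=W'(g')=(l+1)\tau+\varepsilon,\qquad W'(g)=W(g')=(l+1)\tau. \]
By \eqref{eq:U2}, both $U_\nu(g)$ and $U_\nu(g')$ are at least $(l+1)\tau+\frac\varepsilon2-o(1)$. The same then holds for $U_\nu(t^{l+1})=U_\nu(g'-g)$. Setting $x=\frac{\varepsilon}{2(l+1)}$, we get $U_\nu(t)\ge\tau+x-o(1)$. By \eqref{eq:U1},
\begin{equation}\label{eq:gain}
A_{C,\Theta_C}(U_\nu)\le A-lx+o(1).
\end{equation}

Now write $f=t^{k-l-1}g+q$. Then $\xi q=0$, and $q$ is either zero or homogeneous of weight $k\tau+\varepsilon$. So $U_\nu(q)\ge k\tau+\varepsilon-o(1)$ by \eqref{eq:U2}. The bounds above give $U_\nu(t^{k-l-1}g)\ge k\tau+kx-o(1)$. Since $W(f)=k\tau+\varepsilon$ and $\varepsilon=2(l+1)x$, it follows that
\begin{equation}\label{eq:loss}
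U_\nu(f)\ge W(f)-x\max\{0,\,2(l+1)-k\}-o(1).
\end{equation}
We have $A_{C,D_C}(U)=A_{C,\Theta_C}(U)-cU(f)$ for every $U$. Combining \eqref{eq:gain} and \eqref{eq:loss}, we obtain
\[ A_{C,D_C}(U_\nu)\le A_{C,D_C}(W)-x\min\{l,\ l+ck-2c(l+1)\}+o(1). \]
The expression $l+ck-2c(l+1)$ is affine in $l$. At $l=0$ it equals $c(k-2)$, which is nonnegative because $k\ge2$. At $l=k-1$ it equals $k-1-ck$, which is nonnegative because $c\le1-\frac1k$. So the minimum is nonnegative.
\end{proof}

\subsection{The midpoint filtration}
For nonzero $s\in R_m$, define
\[ N(s)=\max\Big\{\min_i\tfrac12\big(W(s_i)+W'(s_i)\big)\ :\ s=\sum_is_i,\ s_i\in R_m\Big\}-mA_{C,D_C}(W). \]
This is a filtration of $R$.

\begin{lemma}\label{lem:strict}
We have $I(N)<I(N_w)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cox}, $N_w=W-mA_{C,D_C}(W)$ on $R_m$. Decompose $R_m$ into Jordan blocks of $\xi$ spanned by homogeneous elements. Identify a block of dimension $d+1$ with the polynomials of degree at most $d$ in a variable $y$, so that $\xi=d/dy$ and each $y^i$ is homogeneous. Then $N_w(y^i)=\lambda+(i-\frac d2)\varepsilon$ for some $\lambda$ depending on the block, and $|\lambda|/m$ is bounded independently of $m$ and of the block. The $y^i$ from all blocks form a basis adapted to $N_w$.

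The polynomials $y^i(y+1)^{d-i}$ form another basis of the block. The map $e^{-\xi}$ sends $y^i(y+1)^{d-i}$ to $(y-1)^iy^{d-i}$. So $W$ and $W'$ take the values $W(y^i)$ and $W(y^{d-i})$ on this polynomial. It follows that $N\ge\lambda$ on the whole block, which therefore contributes at most $(d+1)e^{-\lambda/m}$ to the sum bounding $I(N)$. Its contribution to the sum defining $I(N_w)$ is
\[ e^{-\lambda/m}\sum_{i=0}^d\cosh\Big(\frac{(i-d/2)\varepsilon}m\Big)\ge(d+1)e^{-\lambda/m}\Big(1+\frac{\varepsilon^2d^2}{24m^2}\Big). \]

It remains to show that blocks with $d/m$ bounded away from zero fill a positive proportion of $R_m$. Choose $s\in R_{m_0}$ with $\xi s\ne0$, and put $j=\lfloor m/2m_0\rfloor$. The degree with respect to a locally nilpotent derivation is additive on a domain. Hence $\xi^j$ is injective on $s^jR_{m-jm_0}$. So the blocks with $d\ge j$ have total dimension at least
\[ \dim R_{m-jm_0}=\big(2^{-\dim Z}+o(1)\big)\dim R_m.\qedhere \]
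\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $u_\nu$ be the restriction of $U_\nu$ to $\CC(Z)$. Lemma~\ref{lem:cox}, inequality \eqref{eq:U2}, and Lemma~\ref{lem:A} give $\liminf_\nu N_{u_\nu}(s)\ge N(s)$ for every nonzero $s\in R_m$. By Lemmas~\ref{lem:semicont} and~\ref{lem:strict},
\[ \limsup_\nu\tb_{Z,D}(u_\nu)\le\log I(N)<\log I(N_w)=\tb_{Z,D}(w).\qedhere \]
\end{proof}

\section{Varying the boundary}\label{sec:vary}

In this section, we work in the setting of Theorem~\ref{thm:pairs} and differentiate the optimal degeneration with respect to the equations of the $B_j$.

\begin{notation}\label{not:generic}
Fix a countable algebraically closed field $F\subset\CC$ over which $Y$, the components of $\Delta$, and the $L_j$ are defined. Fix bases $(g_{j\alpha})_\alpha$ of $H^0(Y,k_jL_j)$ defined over $F$. We call $(B_1,\dots,B_p)$ \emph{generic} if
\[ B_j=(f_j=0),\qquad f_j=\sum_\alpha a_{j\alpha}g_{j\alpha}, \]
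where the $a_{j\alpha}\in\CC$ are algebraically independent over $F$. A very general tuple is generic.

Fix a generic tuple, and put $K=F(a_{j\alpha})$ and $D=\Delta+\sum c_jB_j$. Since $c_j<1$, Bertini's theorem shows that $(Y,D)$ is a log Fano pair. Its ring $R$ is defined over $F$, and we write $R_K=R_F\otimes_FK$. Let $v$ be the minimizer of $\tb_{Y,D}$. Let $(Y_0,D_0)$, $\TT$, and $w$ be as in Section~\ref{sec:optimal}.
\end{notation}

The main result of this section is the following.

\begin{proposition}\label{prop:constant}
We have $v(B_j)=0$ for all $j$. Moreover, all the subspaces $\{s\in R_m:v(s)\ge\lambda\}$ are defined over $F$.
\end{proposition}

\subsection{Leading terms of derivations}
The group $\Aut(\CC/K)$ acts on the scheme $Y$ and preserves $D$ and $\tb_{Y,D}$. By the uniqueness in Theorem~\ref{thm:HT}, it fixes $v$. So the subspaces $\{s\in R_m:v(s)\ge\lambda\}$ are defined over $K$. It follows that $\gr_vR=(\gr_vR_K)\otimes_K\CC$, and that $\gr_vR_K$ is finitely generated over $K$.

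An $F$-linear derivation $\partial$ of $K$ acts on $R_K$ and on $K(Y)$ through the coefficients.

\begin{lemma}\label{lem:leading}
There is a smallest $\rho\ge0$ such that $v(\partial s)\ge v(s)-\rho$ for all homogeneous $s\in R_K$. The same inequality holds on $K(Y)$. If $\rho>0$, then there is a nontrivial $\Ga$-action on $Y_0$, normalized by $\TT$, whose generator $\xi$ has the following properties.
\begin{enumerate}
\item For nonzero $\varphi\in K(Y)$, we have $\xi(\ini\varphi)=\ini(\partial\varphi)$ if $v(\partial\varphi)=v(\varphi)-\rho$, and $\xi(\ini\varphi)=0$ otherwise.
\item If a divisor $\Gamma$ on $Y$ is defined over $F$, then $\Gamma_0$ is $\Ga$-invariant.
\item The divisor $D_0$ is not $\Ga$-invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose finitely many homogeneous $s_i\in R_K$ whose initial forms generate $\gr_vR_K$. Every homogeneous $s\in R_K$ is a $K$-linear combination of monomials in the $s_i$, each of value at least $v(s)$. By the Leibniz rule, the number
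\[ \rho=\max\big\{0,\ \max_i\big(v(s_i)-v(\partial s_i)\big)\big\} \]
has the required property. The quotient rule extends the inequality to $K(Y)$.

Assume that $\rho>0$. Let $\xi(\ini s)$ be the class of $\partial s$ in weight $v(s)-\rho$. This defines a nonzero derivation of $\gr_vR_K$. It is $K$-linear, because the term $(\partial a)s$ in $\partial(as)$ has value greater than $v(s)-\rho$. Extend it $\CC$-linearly to $\gr_vR$. It preserves the degree $m$ and lowers weights by $\rho$. So it is locally nilpotent, and it generates a $\Ga$-action normalized by $\TT$. Part (1) follows from the quotient rule.

For (2), we may assume that $\Gamma$ is prime. Its ideal in $R_K$ is stable under $\partial$, so its initial ideal is stable under $\xi$.

For (3), choose nonzero elements $s,s'\in\gr_vR$ of the same degree, each of a single weight, with $\xi s\ne0$ and $\xi s'=0$. Then $w(e^\xi(s/s'))<w(s/s')$. Thus the action is nontrivial and does not fix $w$. But $w$ is the unique minimizer of $\tb_{Y_0,D_0}$ by Theorem~\ref{thm:HT}, so it is fixed by every automorphism of $(Y_0,D_0)$.
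\end{proof}

\subsection{Proof of Proposition~\ref{prop:constant}}
Since $L_j$ is globally generated, it has a section $t_j$ defined over $F$ with $v(t_j)=0$. Put
\[ T_j=(t_j=0),\qquad\varphi_j=f_j/t_j^{k_j}\in K(Y),\qquad z_j=\ini(\varphi_j). \]
Then $w(z_j)=v(\varphi_j)=v(B_j)$, and \eqref{eq:divin} gives
\begin{equation}\label{eq:divz}
\divi(z_j)=B_{j,0}-k_jT_{j,0}.
\end{equation}
Let $\partial$ be any derivation with $\rho>0$. By Lemma~\ref{lem:leading}(2), the divisors $\Delta_0$ and $T_{j,0}$ are $\Ga$-invariant. By \eqref{eq:divz}, so is $B_{j,0}$ whenever $\xi(z_j)=0$. Lemma~\ref{lem:leading}(3) therefore shows:
\begin{equation}\label{eq:moves}
\text{if }\rho>0,\text{ then }\xi(z_j)\ne0\text{ for some }j.
\end{equation}

Suppose that $v(B_j)>0$ for some $j$, say $\varepsilon=v(B_1)>0$. The section $t_1^{k_1}$ is an $F$-linear combination of the $g_{1\alpha}$. So some $F$-linear combination $\partial$ of the derivations $\partial/\partial a_{1\alpha}$ satisfies
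\[ \partial\varphi_1=1,\qquad\partial\varphi_j=0\quad(j\ge2). \]
The first equation gives $\rho\ge\varepsilon>0$. The second gives $\xi(z_j)=0$ for $j\ge2$. By \eqref{eq:moves} we have $\xi(z_1)\ne0$, and so $\xi(z_1)=1$ by Lemma~\ref{lem:leading}(1).

Now apply Proposition~\ref{prop:key} to $(Y_0,D_0)$ with $k=k_1$, $c=c_1$, and
\[ \Theta=\Delta_0+\sum_{j\ge2}c_jB_{j,0},\qquad B=B_{1,0},\qquad T=T_{1,0},\qquad z=z_1. \]
It shows that $w$ does not minimize $\tb_{Y_0,D_0}$, which contradicts Theorem~\ref{thm:HT}. Hence $v(B_j)=0$ for all $j$.

For the second assertion, let $\partial$ be any of the derivations $\partial/\partial a_{j\alpha}$. For every $i$ we have
\[ v(\partial\varphi_i)=v(\partial f_i)\ge0=v(\varphi_i). \]
If $\rho$ were positive, Lemma~\ref{lem:leading}(1) would give $\xi(z_i)=0$ for all $i$, contrary to \eqref{eq:moves}. So $\rho=0$, and each subspace $\{s\in R_{K,m}:v(s)\ge\lambda\}$ is stable under all the $\partial/\partial a_{j\alpha}$. Write this subspace in reduced row echelon form with respect to a basis of $R_{F,m}$. The derivative of a row lies in the subspace and vanishes in all pivot columns, so it is zero. Thus all entries lie in $F$. \qed

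\section{Proofs of main theorems}\label{sec:proofs}

We prove Theorems~\ref{thm:optimal}, \ref{thm:pairs}, and~\ref{thm:covers} in this order, and then Corollaries~\ref{cor:prop} and~\ref{cor:explicit}.

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
Any two generic tuples are conjugate under an element of $\Aut(\CC/F)$, and this element carries one minimizer to the other. By Proposition~\ref{prop:constant}, it preserves the subspaces $\{s\in R_m:v(s)\ge\lambda\}$, which determine $v$. So the two minimizers agree. The same proposition gives $v(B_j)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Put $D=\Delta+\sum c_jB_j$. Since $A_{Y,D}\le A_{Y,\Delta}$, we have $\delta(Y,D)\le\delta(Y,\Delta;H)$. For the other inequality, Theorem~\ref{thm:constr} lets us assume that the tuple is generic.

First suppose that $\delta(Y,\Delta;H)\ge1$, and let $v$ be the minimizer of $\tb_{Y,D}$. By \eqref{eq:jensen} and Proposition~\ref{prop:constant},
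\[ \tb_{Y,D}(v)\ge A_{Y,D}(v)-S_H(v)=A_{Y,\Delta}(v)-S_H(v)\ge0. \]
So $(Y,D)$ is K-semistable.

In general, take a rational number $\lambda$ with $0<\lambda<\min\{1,\delta(Y,\Delta;H)\}$. Choose $e\ge1$ such that $L_{p+1}=eH$ is very ample, and set $k_{p+1}=2$ and $c_{p+1}=(1-\lambda)/2e\le\frac12$. Extend the given tuple to a generic one by adding $B_{p+1}\in|2L_{p+1}|$. The anticanonical class of the enlarged pair is $\lambda H$, and $\delta(Y,\Delta;\lambda H)\ge1$. By the first case, the enlarged pair is K-semistable. Hence
\[ A_{Y,D}(E)\ge A_{Y,D+c_{p+1}B_{p+1}}(E)\ge\lambda S_H(E) \]
for all $E$, that is, $\delta(Y,D)\ge\lambda$. Letting $\lambda$ increase finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:covers}]
Let $B$ be the branch divisor of $\pi\colon X\to Y$. Then $\pi$ is Galois and $K_X=\pi^*(K_Y+(1-\frac1k)B)$. Apply Theorem~\ref{thm:galois}, and then Theorem~\ref{thm:pairs} with $\Delta=0$, $p=1$, and $c_1=1-\frac1k$.
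\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prop}]
We have $H\sim_\QQ-(1-(k-1)\mu)K_Y$, so $\delta(Y;H)=\delta(Y)/(1-(k-1)\mu)$. This gives (1).

For (2), the branch divisor $B$ is general in $|jkM|$. Choose a rational $c'$ with $1-\frac1k<c'\le1-\frac1{jk}$ and $c'k\mu<1$. By Theorem~\ref{thm:pairs}, the pair $(Y,c'B)$ is K-semistable. For each $E$, the function
\[ c\longmapsto A_{Y,cB}(E)-(1-ck\mu)S_{-K_Y}(E) \]
is affine. It is positive at $0$ and nonnegative at $c'$, so it is positive at $1-\frac1k$. Thus $(Y,(1-\frac1k)B)$ is K-stable, and $X$ is K-polystable by Theorem~\ref{thm:galois}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:explicit}]
Put $c=1-\frac1k$.

(1) Write $Y=G/P$ with $G$ semisimple and simply connected, and choose $F$ so that the action is defined over $F$. Then $G(F)$ permutes the generic members $B\in|kL|$. So it fixes the valuation $v$ of Theorem~\ref{thm:optimal}. Since $G(F)$ is Zariski dense in $G$, the closure of the center of $v$ is $G$-invariant, hence equal to $Y$. Therefore $v$ is trivial and $\tb_{Y,cB}\ge0$. We conclude by Theorems~\ref{thm:constr} and~\ref{thm:galois}.

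(2) By \cite[\S7]{BJ20}, we have $\delta(Y;H)^{-1}=\max_i(\langle\bar x,n_i\rangle+b_i)$. So the criterion follows from Theorem~\ref{thm:covers}.

Now assume that $\delta(Y;H)>1$. We imitate the usual argument for Fermat hypersurfaces \cite{AGP,Zhu21}. Let $\Sigma$ be the toric boundary, let $\phi\colon Y\to Y$ extend the $k$-th power map of the torus, and let $B'\in|L|$ be general. Then $\Sigma+B'$ has simple normal crossings, and $B=\phi^*B'$ is a smooth member of $|kL|$. The map $\phi$ is Galois, and
\[ K_Y+cB=\phi^*\big(K_Y+c(\Sigma+B')\big),\qquad -\big(K_Y+c(\Sigma+B')\big)\sim_\QQ\tfrac1kH. \]
Since $(Y,\Sigma+B')$ is log canonical, $A_{Y,c(\Sigma+B')}\ge\frac1kA_Y$. Hence $\delta(Y,c(\Sigma+B'))\ge\delta(Y;H)>1$. Applying Theorem~\ref{thm:galois} twice, we see that the cyclic cover branched along $B$ is K-polystable.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $B\subset\PP^n$ be a smooth hypersurface of degree $k\le n$, and let $H=-(K_{\PP^n}+cB)$ with $0<c<1$. Then $\delta(\PP^n;H)>1$. On the other hand,
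\[ A_{\PP^n,cB}(B)-S_H(B)=1-c-\frac{n+1-ck}{k(n+1)}=1-\frac1k-\frac{nc}{n+1}. \]
For any fixed $c>1-\frac1k$, this is negative when $n$ is large. So the bound on the coefficients in Theorem~\ref{thm:pairs} is optimal.
\end{remark}

\begin{example}
Let $Y$ be the blow-up of $\PP^2$ at a point, with exceptional curve $E$, and let $\ell$ be the pullback of a line. Let $B\in|2\ell|$ be general, and take a rational $c\in[0,\frac12]$. Then $H=a\ell-E$ with $a=3-2c$. Put
\[ \sigma=\frac{\int_1^ax^2\,dx}{\int_1^ax\,dx}=\frac{2(a^2+a+1)}{3(a+1)}. \]
The values of $S_H$ on the four toric curves are $\sigma-1$, $\sigma/2$, $\sigma/2$, and $a-\sigma$. The last is at most $\frac{a-1}2\le1$. By Theorem~\ref{thm:pairs}, the pair $(Y,cB)$ is K-semistable if and only if $\sigma\le2$, that is, if and only if $c\ge1-\frac{\sqrt3}2$.
\end{example}

\appendix
\section{Log discrepancies on the Cox ring}\label{app:cox}

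In this appendix, we prove Lemma~\ref{lem:cox}. For a rational $m$-canonical form $\Omega$ and a divisorial valuation $u=a\ord_E$, put
\[ \ell_u(\Omega)=a(\ord_E\Omega+m). \]
Extend this linearly to quasi-monomial valuations on log smooth models. In other words, $\ell_u(\Omega)$ is the value of $u$ on the coefficient of $\Omega$ with respect to a local generator of the logarithmic $m$-canonical forms. This number is unchanged if we pull $\Omega$ back to a finite field extension and extend $u$. It is also unchanged if we adjoin a variable $y$, extend $u$ monomially in $y$, and replace $\Omega$ by $\Omega\wedge(dy/y)^{\otimes m}$.

\begin{proof}[Proof of Lemma~\ref{lem:cox}]
Let $s\in R_m$ be nonzero. There is a rational $m$-canonical form $\Omega$ on $Z$ with divisor $-mD-\divi(s)$, and
\[ \ell_u(\Omega)=mA_{Z,D}(u)-u(s). \]
Choose $\Cl(Z)$-homogeneous rational functions $y_1,\dots,y_b$ on $C$ whose classes form a basis of $\Cl(Z)$ modulo torsion. Over the smooth locus of $Z$, the form $\bigwedge_idy_i/y_i$ is an invariant generator of the relative canonical bundle of the torsor. So $\Omega_C=\Omega\wedge(\bigwedge_idy_i/y_i)^{\otimes m}$ has divisor $-mD_C-\divi_C(s)$ on $C$, and
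\[ \ell_U(\Omega_C)=mA_{C,D_C}(U)-U(s). \]
We have $\CC(C)=M(y_1,\dots,y_b)$, where $M$ is the field of invariants of the Cox torus, and $M$ is finite over $\CC(Z)$. The valuation $U$ is invariant, so it is monomial in the $y_i$ over $M$. Hence $\ell_U(\Omega_C)=\ell_u(\Omega)$, which is the stated formula.

By equivariant resolution, $(C,D_C)$ is klt once $A_{C,D_C}(U)>0$ for every invariant divisorial $U$ centered on $C$. Choose $m>0$ and $s\in R_m$ with $u(s)=0$. The formula gives
\[ mA_{C,D_C}(U)=U(s)+mA_{Z,D}(u). \]
Both terms are nonnegative, and the second is positive if $u$ is nontrivial. If $u$ is trivial, then $U$ is given by a nonzero linear function on $\Cl(Z)\otimes\RR$ that is nonnegative on effective classes. The ample class $H$ lies in the interior of the effective cone, so $U(s)>0$.
\end{proof}

\end{document}
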